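\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem*{cor}{Corollary}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Cr}{\mathbf{Cr}}
\newcommand{\NL}{\mathcal N}

\begin{document}
\title{Scalings in Circle Maps with a Flat Spot:\\ Universality for Every Irrational Rotation Number}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Two $C^3$ circle maps with a flat spot, the same real critical exponent $\nu>2$ and the same irrational rotation number are shown to be $C^1$-conjugate on their non-wandering sets. No arithmetic condition is needed. Their scalings approach each other exponentially fast, and the Hausdorff dimension of the non-wandering set is universal and uniformly smaller than $1$. The parameter scalings at the golden mean are also shown to have a universal limit. The proof covers a wide range of asymmetric exponents as well.
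\end{abstract}

\section{Introduction}
\subsection{Maps with a flat spot}

Monotone circle maps which collapse one arc to a point occur as return maps of Cherry flows. Graczyk, \'Swi\c{a}tek, Tangerman and Veerman \cite{GSTV} (published with Jonker as \cite{GJSTV}) found that the geometry of such maps changes from degenerate to bounded when the critical exponent exceeds $2$. They conjectured that the bounded geometry is universal, and left open which rotation numbers should be allowed. We show that all irrational numbers can be allowed.

\paragraph{The class of maps.}
Let $f$ be a continuous, weakly order-preserving circle map of degree one, and $U$ an open arc, such that:
\begin{enumerate}
\item $f$ is constant on $U$, and is a $C^3$-diffeomorphism off $\overline U$.
\item Just to the right and just to the left of $U$, respectively,
\[ f(x)=f(U)\pm|\varphi_\pm(x)|^{\ell_\pm}, \]
where $\varphi_\pm$ is a local $C^3$-diffeomorphism vanishing at the corresponding endpoint of $U$.
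\end{enumerate}
When $\ell_\pm\ge2$, this includes the form $h(|x-b|^\ell)$ used in \cite{GSTV}, provided $h$ is $C^3$. We call the critical exponent $(\ell_-,\ell_+)$ \emph{admissible} if
\[ \frac1{\ell_-}+\frac1{\ell_+}<1\qquad\text{and}\qquad\min(\ell_-,\ell_+)>\frac43 . \]
A symmetric exponent $(\nu,\nu)$ is admissible exactly when $\nu>2$.

\paragraph{Basic notations.}
We put the critical value $f(U)$ at $0$. The rotation number is $\rho=[a_1,a_2,\dots]$, with $q_{n+1}=a_{n+1}q_n+q_{n-1}$. The non-wandering set and the scalings are
\[ K=S^1\setminus\bigcup_{i\ge0}f^{-i}(U),\qquad
\sigma(n)=\frac{\dist(U,f^{q_n}(U))}{\dist(U,f^{q_{n-2}}(U))}. \]
Objects attached to a second map $\tilde f$ carry a tilde.

\paragraph{Previous related results.}
For symmetric exponents, \cite{GSTV,GJSTV} show that $\sigma(n)\to0$ if $\nu\le2$. For $\rho$ of bounded type they show that $\dim_HK<1$, and that $\liminf\sigma(n)>0$ if $\nu>2$. Palmisano proved $\dim_HK>0$ in the latter case \cite{P1}, and obtained the lower bound on the scalings for all irrational $\rho$ when $\nu\ge3$ \cite{P2}. Asymmetric exponents are studied in \cite{Gr,PT,T1}.

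The closest result on conjugacies is Palmisano's theorem \cite{P3}: for bounded type and bounded geometry, the conjugacy on $K$ extends quasi-symmetrically. For the golden mean and exponents in $(1,2)$, smooth rigidity fails \cite{MP,T2}.

For critical circle homeomorphisms of odd integer order, $C^1$ rigidity holds for every irrational $\rho$ \cite{KT,GMM}, while $C^{1+\alpha}$ rigidity can fail \cite{Av}. That theory rests on holomorphic dynamics. Orders close to odd integers are treated by perturbation in \cite{GY}.

\subsection{Statement of results}

In the first two theorems, $f$ and $\tilde f$ have the same admissible exponent and the same irrational rotation number, which is arbitrary.

\begin{thm}
There is a $C^1$-diffeomorphism $h$ of the circle with $h(K)=\tilde K$ and $h\circ f=\tilde f\circ h$ on $K$. At the critical value, $h(x)=h'(0)x+O(|x|^{1+\gamma})$ for some $\gamma>0$.
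\end{thm}

\begin{cor}
For admissible exponents, $\dim_HK$ depends only on the exponent and on $\rho$. There is $c=c(\ell_-,\ell_+)>0$ such that $c\le\dim_HK\le1-c$ for all irrational $\rho$.
\end{cor}

\begin{thm}
The scalings are bounded away from zero, and $|\sigma(n)-\tilde\sigma(n)|\le C\lambda^n$ for some $\lambda<1$. For the golden mean and the exponent $(\nu,\nu)$, $\nu>2$, they converge exponentially fast to a limit which depends only on $\nu$.
\end{thm}

\paragraph{Parameter scalings.}
A \emph{monotone family} is a family $f_t$ in our class with constant exponent and $\partial_tf_t>0$, such that the critical value, the maps $\varphi_\pm$, and $f_t$ off the flat spot are jointly $C^3$. Let $\mathcal L_n$ be the interval of those $t$ for which the rotation number of $f_t$ is the $n$-th convergent of that of $f_0$.

\begin{thm}
Let two monotone families have the same admissible exponent and, at $t=0$, the same rotation number of bounded type. Then $|\tilde{\mathcal L}_n|/|\mathcal L_n|$ has a finite positive limit. For the golden mean and the exponent $(\nu,\nu)$, $\nu>2$, the parameter scalings $|\mathcal L_n|/|\mathcal L_{n-2}|$ converge to a limit which depends only on $\nu$.
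\end{thm}

\paragraph{Comments.}
For $C^3$ maps, these theorems prove Conjectures 1 and 2 of \cite{GSTV}, and the conjecture made there that parameter scalings have a universal limit. Conjecture 2 is read on $K$, where the conjugacy is unique.

Three restrictions remain. We need $C^3$ smoothness, where \cite{GSTV} assumes $C^2$. Theorem 3 is proved only for bounded type. Finally, we do not know whether the condition $\min\ell_\pm>4/3$ can be dropped in the asymmetric case. It is used only in Appendix A.

To prove Theorem 1 we join periodic approximations of $f$ and $\tilde f$ by a path, and show that small-scale ratios change exponentially slowly along it. The velocities of dynamically defined points are obtained by iterating a linearized version of Thurston's pull-back \cite{DH}. The main observation is that cutting a vector field at the critical value and taking roots on both sides decreases its $H^{3/2}$ norm, which is the Weil--Petersson norm of \cite{NV}. At low frequencies this decrease is precisely the inequality $1/\ell_-+1/\ell_+<1$. The amount lost bounds a sum of squares, over all scales, of the variations of the geometry.

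\subsection{Technical tools}

The letters $c,C>0$ and $\theta\in(0,1)$ denote constants which may change from line to line, and $\asymp$ means equality up to a bounded factor. Write $\NL\phi=\phi''/\phi'$, and $S\phi$ for the Schwarzian derivative.

We work with the inverse map $g=f^{-1}:S^1\setminus\{0\}\to S^1\setminus\overline U$. Put $\beta_\pm=1/\ell_\pm$. For small $\pm x>0$ we have $g(x)=\gamma_\pm(|x|^{\beta_\pm})$, where $\gamma_\pm$ is a local $C^3$-diffeomorphism which sends negative numbers into $U$. With $|x|$ denoting the distance to $0$,
\begin{equation}\label{basic}
g'\ge c,\qquad c|x|^{-2}-C\le Sg\le C|x|^{-2}.
\end{equation}
Near $0$ we also have
\begin{equation}\label{nonl}
\NL g=\frac{\beta_\pm-1}{x}+\psi,\qquad|\psi|+|x\psi'|\le C|x|^{\beta_\pm-1}.
\end{equation}

\paragraph{The cross-ratio inequality \cite{Sw,GSTV,Gr}.}
For three consecutive arcs let
\[ \Cr(A,J,A')=\frac{|A|\,|A'|}{|A\cup J|\,|J\cup A'|}. \]
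Suppose that for $0\le i<n$ the arcs $f^i(J)$ miss $U$, and the arcs $f^i(A\cup J\cup A')$ cover each point at most $k$ times. Then $f^n$ multiplies $\Cr$ by at most a constant $C_k$. This constant is uniform for maps with uniform bounds on $|U|$ and on the derivatives of $g$ and $\gamma_\pm$.

\paragraph{The Distortion Lemma.}
Suppose that $g^n$ is a diffeomorphism on $T$, that $\sum_{i<n}|g^iT|\le2$, and that both components of $T\setminus J$ have length at least $c|J|$. Then $g^n$ has bounded distortion on $J$, and $|\NL g^n|\le C/|J|$ there.

The first claim is the real Koebe principle \cite[Ch.~IV]{MS}, which applies since $Sg\ge-C$. It gives $Sg^n\ge-C|J|^{-2}$ on a definite neighborhood of $J$. So $y=(Dg^n)^{-1/2}$ satisfies $y''\le Cy/|J|^2$ there. As the values of $y$ are comparable, the second claim follows.

\paragraph{The Composition Lemma.}
Let $\phi_1,\dots,\phi_n$ be increasing $C^3$-diffeomorphisms of $[0,1]$ depending on a parameter $s$, with $\sum\|\NL\phi_i\|_{C^1}\le C$. Then $\Phi_n=\phi_n\circ\dots\circ\phi_1$ satisfies
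\[ \|\partial_s\Phi_n\|_{C^2}\le C'\sum_i\|\partial_s\NL\phi_i\|_{C^0}. \]
This is an infinitesimal form of Martens' Sandwich Lemma \cite{Ma}. To prove it, differentiate $\NL\Phi_{i+1}=\NL\Phi_i+(\NL\phi_{i+1}\circ\Phi_i)\Phi_i'$. Then use $\|\partial_s\Phi_i\|_{C^2}\le C\|\partial_s\NL\Phi_i\|_{C^0}$ and Gronwall's inequality.

\section{Estimates valid for any rotation number}

The bounds of this section are a tool. We prove them because they are needed uniformly, and for periodic approximations as well.

Fix an irrational $\rho$. Say that $f$ is \emph{closed at level $N$} if its rotation number is $[a_1,\dots,a_{N-10},1,\dots,1]$, with $N+1$ entries, and $f^{q-1}(0)$ is the midpoint of $U$, where $q=q_N+q_{N-1}$. For such a map, $a_n$ and $q_n$ refer to this finite fraction. For a map with rotation number $\rho$ put $N=q=\infty$.

Estimates are stated for levels $n\ge n_0$, and $n_0$ will be increased finitely many times. In this section the constants depend only on the bounds for $g$. The level $n_0$ may also depend on $\rho$, but not on $N$.

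\subsection{Gaps and bridges}

The \emph{gaps} are the arcs $G_j=g^{j-1}(U)$, $1\le j\le q$. They are ordered like an orbit of the rotation. The image of the midpoint of $U$ is the \emph{center} of $G_j$, and divides it into two \emph{half-gaps}. Let $x_n$ be the endpoint of $G_{q_n}$ nearer to $0$. These points alternate sides. Writing intervals without regard to the order of their endpoints, put
\[ d_n=|x_n|,\quad J_n=[0,x_n],\quad I_n=J_{n-1}\cup J_n,\quad M_n=G_{q_n+q_{n-1}}. \]
Let $F_n$ be $g^{q_n}$ on the side of $x_{n-1}$, so that $F_n(0)=x_n$. Let $\beta_n\in\{\beta_\pm\}$ be the exponent of that side.

The first return map of $g$ to $I_n$ is the \emph{pair of level $n$}, namely $(F_n|J_{n-1},F_{n-1}|J_n)$. It is injective, and
\[ I_n=F_{n-1}(J_n)\sqcup M_n\sqcup F_n(J_{n-1}). \]
For $n<N$ and $a=a_{n+1}$ we have $F_{n+1}=F_n^aF_{n-1}$, $x_{n+1}=F_n^a(x_{n-1})$, $M_{n+1}=F_n^a(M_n)$, and
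\begin{equation}\label{split}
I_n\setminus I_{n+1}=J_{n-1}\setminus J_{n+1}=\bigsqcup_{j=0}^{a-1}\Delta_j,\qquad\Delta_j=F_n^j\big(F_{n-1}(J_n)\cup M_n\big).
\end{equation}
The center of $M_N$ is $0$.

The \emph{bridges of level $n$} are the components of the complement of $G_1\cup\dots\cup G_{q_n+q_{n-1}}$. They are the arcs $g^iJ_{n-1}$, $1\le i\le q_n$, and $g^iJ_n$, $1\le i\le q_{n-1}$. At the next level the latter persist, and the former split according to (\ref{split}). The \emph{pieces of level $n$} are the bridges of level $n$ together with the half-gaps removed in passing from level $n-1$ to level $n$.

\subsection{Geometric bounds}

The first lemma uses the shortest-interval argument of \cite{Sw} and \cite[Section 2.1]{GSTV}. Put $o_i=f^i(0)$.

\begin{lem}\label{gap}
For $n\le N-7$ we have $|G_{q_n}|\ge cd_n$ and $|o_{2q_n}|\ge cd_n$.
\end{lem}
\begin{proof}
Let $A_k$ be the shortest of the arcs $A_i=[o_i,o_{i+q_n}]$, $0\le i<q_{n+1}$. Only the last of these arcs meets $U$. Let $A=[o_{q_n},o_{3q_n}]$, and let $A'$ join $0$ to the far end of $G_{2q_n}$. Each of $f^k(A)$ and $f^k(A')$ contains some $A_i$. So the $k$-th image of $(A',A_0,A)$ has cross-ratio at least $1/4$, and the cross-ratio inequality gives $|A|\ge c|A_0|$.

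It follows that $|gA|\ge c|gA_0|$, so $\Cr(U,gA_0,gA)\ge c$. This triple is the image of $(G_{q_n},J_n,[0,o_{2q_n}])$ under $f^{q_n-1}$. A second use of the inequality finishes the proof.
\end{proof}

Since $G_{q_{n+2}}\subset J_n$, we get $d_{n+2}\le\theta d_n$.

For a bridge $B=g^iJ_{n-1}$, $1\le i\le q_n$, write
\[ g^i(x)=\Psi_B\big(|x/x_{n-1}|^{\beta_n}\big),\qquad\Psi_B(X)=g^{i-1}\gamma_\pm\big(d_{n-1}^{\beta_n}X\big). \]
Let $\Phi_B$ be $\Psi_B$ followed by the affine map which makes it fix $0$ and $1$. Apply the Distortion Lemma to $T=U\cup g(J_{n-1}\cup G_{q_{n-1}})$. It shows that $\Phi_B$ has bounded distortion and bounded nonlinearity on $[-1,1+c]$, whenever $|G_{q_{n-1}}|\ge cd_{n-1}$.

Define $\mu_n$ by $|F_nJ_{n-1}|=e^{-\mu_n}d_{n-1}$. For $0<x/x_{n-1}\le1+c$ we obtain
\begin{equation}\label{power}
|F_nx-x_n|\asymp e^{-\mu_n}d_{n-1}\Big|\frac{x}{x_{n-1}}\Big|^{\beta_n},\quad
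F_n'(x)\asymp\frac{|F_nx-x_n|}{|x|},\quad|\NL F_n(x)|\le\frac C{|x|}.
\end{equation}
The \emph{basic intervals} of level $n$ are $J_{n-1}$, $J_n$, $F_nJ_{n-1}$, $F_{n-1}J_n$ and the two halves of $M_n$.

\begin{prop}\label{bounds}
For $n_0\le n\le N$, the basic intervals and $G_{q_n}$ have length $\asymp d_n$, and $F_n'\ge c$ on $J_{n-1}$.
\end{prop}
\begin{proof}
We derive a form of the recursion in \cite[Proposition 3.1]{GSTV} whose errors do not depend on the $a_n$. Put $a=a_{n+1}$, $\beta=\beta_n$ and $t_i=|F_n^ix_{n-1}|$. By (\ref{power}),
\begin{equation}\label{ti}
t_{i+1}+d_n\asymp e^{-\mu_n}t_0(t_i/t_0)^\beta\qquad(0\le i<a).
\end{equation}

\emph{Step 1: $t_{a-1}\ge cd_n$ for $n\le N-7$.}
If $a=1$, then $M_n=F_n(G_{q_{n-1}})$ gives $t_0\ge|M_n|\ge c|F_nJ_{n-1}|\ge cd_n$. If $a\ge2$, then $t_{a-2}\ge|o_{2q_n}|\ge cd_n$. In that case either $t_{a-1}>d_n$, or $(t_{a-1}/t_{a-2})^\beta\asymp(t_a+d_n)/(t_{a-1}+d_n)\ge1/2$.

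Let now $n\le N-8$. Step 1 gives $\mu_n\ge-C$ and $t_i\asymp t_i+d_n$ for $i<a$. At the next level it gives $t_a=d_{n+1}\le Cd_n$. When (\ref{ti}) is iterated, the logarithmic errors form a geometric series. Thus, with $\alpha_n=\beta_n^{a_{n+1}}$,
\begin{equation}\label{lam}
\log\frac{t_0}{t_i+d_n}=\mu_n\frac{1-\beta^i}{1-\beta}+O(1),\qquad
\log\frac{d_{n-1}}{d_n}=\mu_n\frac{1-\alpha_n}{1-\beta_n}+O(1).
\end{equation}

\emph{Step 2: with $P=F_{n-1}J_n$, we have $\mu_{n+1}\le\log(t_0/|P|)+C\log(2+|\mu_n|)$.}
We may assume that $F_n^aP=F_{n+1}J_n$ is shorter than $d_n/2$. It has $x_{n+1}$ as an endpoint, so its distance from $x_n$ is at least $d_n/2$. The formula for $F_n'$ in (\ref{power}) then telescopes to
\[ DF_n^i\ge c^{i+1}d_n/t_0\quad\text{on }P,\qquad0\le i\le a. \]
Let $i_0\le C\log(2+|\mu_n|)$ be the least $i\ge0$ with $\beta^i|\mu_n|\le1$. If $a\le i_0$ we are done.

Otherwise $t_{i_0}\asymp t_{a-1}\asymp d_n$ by (\ref{lam}). The bound on $\NL F_n$ and the disjointness of the $\Delta_j$ show that $F_n^{a-1-i_0}:\Delta_{i_0}\to\Delta_{a-1}$ has bounded distortion. Since $\Delta_{a-1}\supset G_{q_{n+1}}$, Lemma \ref{gap} gives $|\Delta_{a-1}|\ge ct_{a-1}$. Also $F_n'\ge c$ on $\Delta_{a-1}$ by (\ref{power}). So the last $a-i_0$ iterates together have derivative at least $c$.

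\emph{Step 3: the recursion.}
By (\ref{power}), $|P|\asymp e^{-\mu_{n-1}}d_{n-2}(d_n/d_{n-2})^{\beta_{n-1}}$. Together with (\ref{lam}) and Step 2, this gives
\[ \mu_{n+1}\le\alpha_{n-1}\mu_{n-1}+\frac{\beta_{n-1}}{1-\beta_n}(1-\alpha_n)\mu_n+C\log(2+|\mu_n|). \]
Add a constant to all $\mu_n$ to make them positive. Since $\beta_-+\beta_+<1$ and $\alpha_n\le\max\beta_\pm$, the coefficient of $\mu_n$ is at most $1-\alpha_n-3\epsilon$ for a fixed $\epsilon>0$. So $Y_n=\mu_n+(\alpha_{n-1}+\epsilon)\mu_{n-1}$ satisfies $Y_{n+1}\le Y_n/(1+\epsilon)+C$.

The initial values are bounded independently of $N$, because $|G_j|\ge c^j$. Hence $\mu_n\le C$ for $n\ge n_0$. By (\ref{lam}) and (\ref{power}), $d_n\asymp d_{n-1}$ and $F_n'\ge c$.

\emph{Step 4: half-gaps and the last levels.}
Let $n\le N-10$ and $j=q_n+q_{n-1}$. The two halves of $M_n$ contain $\Psi_B([-1,0))$ for $B=g^jJ_n$ and for $B=g^jJ_{n+1}$, respectively. Both bridges have length at least $cd_n$, since $F_n',F_{n-1}'\ge c$. This proves the proposition up to level $k=N-10$.

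Every gap in $I_k$ is the image of $M_k$ under boundedly many iterates of the pair of level $k$. So its halves have length at least $cd_k$. Every $J_n$ contains a half of $M_N$, and for $n>k$ the map $F_n$ is a bounded composition of $F_k$ and $F_{k-1}$. This covers the remaining levels.
\end{proof}

By bounded distortion, each bridge loses a definite part of its length within two levels. So the bridges of level $n$ inside $I_m$ have total length at most $C\theta^{n-m}d_m$. Since $|x|\asymp d_m$ on $I_m\setminus I_{m+1}$,
\begin{equation}\label{sum}
\sum_B\frac{|B|}{\dist(B,0)}\le C,
\end{equation}
where $B$ runs over the bridges of level $n$ outside $I_n$.

The chain rule for $S$, with (\ref{basic}) and (\ref{sum}), now shows that all $\Phi_B$ are bounded in $C^3([-c,1+c])$. It also gives
\begin{equation}\label{schw}
SF_n(x)\ge cx^{-2}\qquad(0<x/x_{n-1}\le1+c).
\end{equation}
Indeed, the negative contributions total at most $C+Cx^{-2}\sum_i|g^iJ_{n-1}|^2=o(x^{-2})$.

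\subsection{The bottleneck}

Let $n<N$. Use the coordinate $\pm x/d_n$ in which $J_{n-1}$ lies to the left of $0$. Put $F=F_n$ and $Y=[x_{n-1},x_{n+1}]$. On $Y$ the map $F$ is $C^3$-bounded and $F(x)>x$. Moreover $F(x)-x\asymp|\Delta_j|$ on $\Delta_j$.

\begin{lem}\label{neck}
For small $\delta$, the set $Y_\delta=\{x\in Y:F(x)-x\le\delta\}$ is empty or an interval, and $F''\ge c$ on it. Also $\sum_j|\Delta_j|^{3/4}\le C$.
\end{lem}
\begin{proof}
At the two ends of $Y$, $F(x)-x$ is at least $|M_n|$ and $|M_{n+1}|$ respectively. So a point $x\in Y_\delta$ is at a definite distance $h$ from both ends. Positivity of $F(x)-x$ then gives $|F'(x)-1|\le C\sqrt\delta$. By (\ref{schw}), $F'''\ge c$ on $Y$. Taylor's formula at $x-h$ yields
\[ 0<\delta+C\sqrt\delta\,h+F''(x)h^2/2-ch^3/6. \]
Hence $F''(x)\ge c$. Since $F''$ increases, $Y_\delta$ is an interval.

If $x_*$ minimizes $F(x)-x$, then $F(x)-x\ge c(x-x_*)^2$ on $Y$. The sum is comparable to $\int_Y(F(x)-x)^{-1/4}dx$, which is therefore bounded.
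\end{proof}

\begin{lem}\label{holder}
There is $\kappa>0$ such that, for a bridge $B$ of level $m$, the pieces $A\subset B$ of level $n$ satisfy $\sum|A|^{1-\kappa}\le C\theta^{n-m}|B|^{1-\kappa}$.
\end{lem}
\begin{proof}
For the pieces of level $m+1$ or $m+2$, Lemma \ref{neck} gives $\sum(|A|/|B|)^{3/4}\le C$. For the bridges of level $m+2$ we have $\sum|A|/|B|\le\theta$. By H\"older's inequality, $\sum(|A|/|B|)^{1-\kappa}\le\theta'<1$ for these bridges if $\kappa$ is small. Now iterate.
\end{proof}

\section{Deformations: recursion on the slopes}

From now on, constants may depend on $f$ and $\tilde f$. They do not depend on the level, on $N$, or on the parameter $s$ below.

Lift $g$ and $\tilde g$ to maps $(0,1)\to\mathbb R$ with the same rotation number, and put
\[ g_s=(1-s)g+s\tilde g+\tau(s),\qquad0\le s\le1. \]
This is the inverse of a map $f_s$ in our class, with uniform bounds. We choose $\tau(s)$ so that $f_s$ is closed at level $N$.

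Such a choice exists and is unique, because the lifted difference between $f_s^{q-1}(0)$ and the midpoint of the flat spot decreases strictly with $\tau$. The implicit function theorem shows that $\tau$ is $C^1$. A dot will denote $d/ds$. Differentiating the closing condition shows that a positive combination of values of $\dot g_s$ vanishes. Hence $|\dot\tau|\le\sup|\tilde g-g|$. The rotation number is strictly monotone in $\tau$ at irrational values, so $\tau(0),\tau(1)\to0$ as $N\to\infty$.

Fix $s$ and drop it from the notation. The endpoints and centers of the gaps are the \emph{marked points}. Each has a velocity $\dot x$. The \emph{slope} of a moving interval $A$ is $\omega(A)=\frac d{ds}\log|A|$. Put $\omega_n=\omega(J_n)$. Passing to the moving coordinate $x/d_n$ subtracts $\omega_n$ from all slopes. We use three measures of the variation at level $n$.
\begin{itemize}
\item $\varepsilon_n$ is the largest of the numbers $|\omega(A)-\omega_n|$, for basic intervals $A$ of level $n$, and $|\omega(A)-\omega(B)|$, for pieces $A$ of level $n$ inside bridges $B$ of level $n-1$.
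\item $\eta_n$ is the largest of the numbers $|\omega(A)-\omega_n|$, for basic intervals $A$ of level $n$, and $\|\dot\Phi_B\|_{C^2[0,1]}$, for bridges $B$ of level $n$.
\item $b_n$ is the maximum of $|\dot x/x-\omega_n|$ over the marked points $x\in I_n$ with $|x|\ge cd_n$. Here $c$ is so small that this range contains $I_n\setminus I_{n+1}$ and the endpoints of $M_n$.
\end{itemize}

Velocities and slopes at level $n_0$ are bounded, since they involve a fixed number of iterates. Fix $\vartheta<1$ larger than the rates $\theta$ of Section 2 and than the rate of decay of $d_n^{\beta_\pm}$. Define
\[ e_{n_0}=1,\qquad e_n=\vartheta e_{n-1}+\varepsilon_n. \]
Every piece $A$ of level at most $n$ satisfies
\begin{equation}\label{slopes}
|\omega(A)|\le C\vartheta^{-n}e_n,\qquad|\omega(A)-\omega_m|\le C\sum_{j=m}^n\varepsilon_j\le C\vartheta^{m-n}e_n\ \text{ if }A\subset I_m,
\end{equation}
where $n_0\le m\le n$ and we set $\varepsilon_{n_0}=1$.

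\begin{lem}\label{weak}
We have $\eta_n\le Ce_n$. For each $\epsilon>0$ there are $R$ and $C_\epsilon$ such that, for large $n$,
\[ \eta_n\le\epsilon e_n+C_\epsilon\max_{n-R\le m\le n}b_m. \]
\end{lem}
\begin{proof}
The basic intervals contribute at most $\min(Ce_n,Cb_n)$. By (\ref{sum}) and the Composition Lemma, it remains to sum the quantities
\[ \sup_{0\le t\le1}\Big|\frac d{ds}\big(|B|\,\NL g(x)\big)\Big|,\qquad x=\min B+t|B|, \]
over the bridges $B$ of level $n$ outside $I_n$, and to add the contribution of $\gamma_\pm$.

Consider first the contributions of $\gamma_\pm$, of the term $\psi$ in (\ref{nonl}), and of the bridges outside $I_{n_0}$. Note that $\dot\psi$ obeys the same bound as $\psi$. By (\ref{slopes}), these contributions add up to at most
\[ C\vartheta^{-n}e_n\Big(d_n^{\beta}+\sum_B|B|\dist(B,0)^{\beta-1}\Big)\le Cn(\theta/\vartheta)^ne_n,\qquad\beta=\min\beta_\pm. \]

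For $B\subset I_m\setminus I_{m+1}$ there remains the term $(\beta_\pm-1)\frac{|B|}x\big(\omega(B)-\dot x/x\big)$. It is at most $C(|B|/d_m)\vartheta^{m-n}e_n$ by (\ref{slopes}), and it is also at most $Cb_m$.

The first bound gives a total of $C(\theta/\vartheta)^{n-m}e_n$ for each $m$. This proves $\eta_n\le Ce_n$, and disposes of all $m<n-R$. For the other $m$, take a geometric mean of the two bounds. Lemma \ref{holder} then gives the total $Ce_n^{1-\kappa}b_m^\kappa$, and Young's inequality completes the proof.
\end{proof}

The next lemma handles large partial quotients. It is a linear analogue of the Lipschitz estimate for critical circle maps in \cite{GMM}.

\begin{lem}\label{lip}
For $n<N$ we have $\varepsilon_{n+1}\le C\eta_n$.
\end{lem}
\begin{proof}
Use the setting of Lemma \ref{neck}, with $\eta=\eta_n$, $a=a_{n+1}$ and $z_j=F^j(x_{n-1})$. Thus $\Delta_j=[z_j,z_{j+1})$ and $\|\dot F\|_{C^2(Y)}\le C\eta$.

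\emph{Step 1: a maximum principle.}
Suppose that $v_{j+1}=F'(z_j)v_j+Z(z_j)$, where $|v_0|$, $|v_a|$ and $\|Z\|_{C^2(Y)}$ are at most $1$. We claim that the slopes $y_j=(v_{j+1}-v_j)/|\Delta_j|$, $0\le j\le a$, are bounded.

The points $z_j\notin Y_\delta$ form an initial and a final segment, of at most $C/\delta$ terms. By forward and backward recursion, $|y_j|\le C(\delta)$ within three steps of these segments. So we may assume that $\max|y_i|$ is large and equals $y_j>0$, with $\Delta_{j-1},\Delta_j,\Delta_{j+1}\subset Y_\delta$.

Let $\bar v$ interpolate the $v_i$ linearly, and put $w=\bar v+Z'/F''$. By Lemma \ref{neck}, $w'=y_i+O(1)$ on $\Delta_i\subset Y_\delta$. Varying the identity $|\Delta_{i+1}|=\int_{\Delta_i}F'$ gives
\[ |\Delta_{i+1}|(y_{i+1}-y_i)=\int_{\Delta_i}F''w. \]
The function $w$ increases on $\Delta_j$, and $y_{j+1}\le y_j$. Hence $w(z_j)<0$. So $w\le C\delta y_j$ on $\Delta_{j-1}$, and $y_{j-1}\ge y_j/2$ if $\delta$ is small. But then $w$ increases on $\Delta_{j-1}$ too, and is negative there. This gives $y_j<y_{j-1}$, a contradiction.

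It follows that all $v_j$ are bounded. By the Composition Lemma, the affinely normalized maps $F^j:\Delta_0\to\Delta_j$, $j\le a$, then have bounded variation in $C^2$.

\emph{Step 2: the velocity at the exit.}
Choose the constant $\varkappa$ so that $Z=\dot F-\varkappa$ and $v_0=\dot z_0$ give $v_a=0$. Solving the recursion shows that $\varkappa$ is a weighted mean of quantities of size $O(\eta)$. Apply Step 1 to $Z$. It shows that if $x\in\Delta_0$ has velocity $O(\eta)$, then the true velocity of $F^a(x)$ is
\[ O(\eta)+\varkappa\Sigma(x),\qquad\Sigma(x)=\sum_{j=1}^aDF^{a-j}(F^jx). \]
By bounded distortion, $\Sigma(x)\asymp\Sigma(z_0)$.

Suppose that $Q=\varkappa\Sigma(z_0)=\dot z_a$ is much larger than $\eta$; the other sign is symmetric. Then $\dot F_{n+1}\ge cQ$ on $J_n$, and the center of $M_{n+1}$ has velocity at least $cQ$. Follow this center under the pair of level $n+1$ until it reaches $0$.

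An application of $F_{n+1}$ turns a nonnegative velocity into one of at least $cQ$. The branch $F_n$ is used only immediately after $F_{n+1}$, and leaves a velocity of at least $c'Q-C\eta>0$. So the point $0$ has positive velocity, which is absurd. Thus $|\dot z_a|\le C\eta$.

\emph{Step 3.}
We can now apply Step 1 to the true deformation. The basic intervals of level $n+1$, and the intervals into which (\ref{split}) and the centers divide $J_{n-1}$, have slopes and endpoint velocities $O(\eta)$. The power map and the maps $\Phi_B$ carry this estimate to all bridges $B=g^iJ_{n-1}$.
\end{proof}

Combining the two lemmas, we get constants $R$ and $\vartheta_1<1$ such that, for large $n<N$,
\begin{equation}\label{rec}
e_{n+1}\le Ce_n,\qquad e_{n+1}\le\vartheta_1e_n+C\max_{n-R\le m\le n}b_m.
\end{equation}

\section{Decay of the slopes}

The main estimate of the paper is the following.

\begin{prop}\label{main}
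There is $\Lambda>1$ such that, for $n_0\le k<N$,
\[ \sum_{m=k}^N\frac{b_m^2}{m-k+1}\le C\mathsf M_k^2,\qquad\text{where }\ \mathsf M_k=\max_{k\le n\le N}\Lambda^{k-n}e_n. \]
\end{prop}

\subsection{The energy}

For a vector field $w$ on $\mathbb R$ put
\[ E(w)=\iint\frac{(w'(x)-w'(y))^2}{(x-y)^2}\,dx\,dy=\int|\xi|\,|\widehat{w'}(\xi)|^2d\xi. \]
Let $w$ have compact support and a H\"older continuous derivative, and let $w(0)=0$. Put $u_\pm(t)=w(\pm e^t)/(\pm e^t)$.

We push each half of $w$ forward by $X=|x|^\beta$, where $\beta=\beta_\pm$, and extend it to $X<0$ as follows:
\[ W_\pm(X)=\begin{cases}\beta X\,u_\pm(\beta^{-1}\log X),&X>0,\\
\beta X\,(\mathsf k_\beta*u_\pm)(\beta^{-1}\log|X|),&X<0,\end{cases}
\qquad\mathsf k_\beta(t)=\frac{\beta}{2\pi\cosh(\beta t/2)}. \]
The kernel is positive, has integral $1$, and satisfies $|\mathsf k_\beta'|+|\mathsf k_\beta''|\le C\mathsf k_\beta$. The fields $W_\pm$ again have H\"older continuous derivatives.

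\begin{lem}\label{diss}
For admissible exponents, $E(W_+)+E(W_-)\le E(w)-c\,\mathcal D(w)$, where
\[ \mathcal D(w)=\sum_\pm\iint_{|t-t'|\le1}\frac{(u_\pm(t)-u_\pm(t'))^2}{(t-t')^2}\,dt\,dt'+\int(u_+-u_-)^2dt. \]
\end{lem}
This is proved in Appendix A.

\subsection{The pull-back operator}

Fix $k$, pass to the coordinate $x/d_k$, and divide all velocities by $\mathsf M_k$. Lengths, including the $d_n$, are now measured in this coordinate. Let $I=I_k$, and let $F$ be the pair of level $k$. Its branches are $F(x)=\Psi_\pm(|x|^{\beta_\pm})$. The diffeomorphisms $\Psi_\pm$ and their inverses are $C^3$-bounded on definite neighborhoods of the relevant intervals. On those intervals, $\|\dot\Psi_\pm\|_{C^2}\le C$.

Fix $p>2\max\ell_\pm$. We shall then choose, in this order, small $\delta$, small $\alpha$, and $\Lambda$ close to $1$.

Put $O_\pm=\Psi_\pm([-\delta,0))$. These are short intervals adjacent to $I$ from outside. Let $I^*=I\cup O_+\cup O_-$. The branches of $F$ extend to $I^*$ as iterates of $g$. They map $O_\pm$ onto intervals of length $O(\delta)$ at the two ends of $M_k$.

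Choose a smooth cut-off $0\le\zeta\le1$, equal to $1$ on $[-\delta/2,\infty)$ and to $0$ on $(-\infty,-\delta]$. Choose a field $Z$ supported in $I^*$, with $\|Z\|_{C^2}\le C$, such that $Z\circ F=\dot F$ on $I$ and $Z$ equals the true velocity at the center of $M_k$. Define
\[ Tw=Z+\sum_\pm(\Psi_\pm)_*(\zeta W_\pm). \]
Then $Tw$ is supported in $I^*$, and
\begin{equation}\label{transport}
Tw(Fx)=F'(x)w(x)+\dot F(x)\qquad(x\in I\setminus\{0\}).
\end{equation}
The true velocities satisfy the same equation.

Let $w_0$ be a smooth field supported in $I^*$ which equals the true velocity on the periodic orbit of $0$ in $I$. The operator $T$ preserves these values. So all $w_j=T^jw_0$ are defined, vanish at $0$, and have finite energy.

\begin{lem}\label{flux}
$E(Tw)\le E(w)-c\,\mathcal D(w)+C(1+\|w'\|_p^2)$.
\end{lem}
\begin{proof}
The bilinear form of $E$ satisfies $|E(v_1,v_2)|\le C\|v_1'\|_2\|v_2''\|_2$. We use this three times.

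We have $|u_\pm(t)|\le e^{-t/p}\|w'\|_p$, and the same bound holds up to a constant for $\mathsf k_\beta*|u_\pm|$. Write $V=\zeta W_\pm$. By H\"older's inequality and the choice of $p$,
\[ \|V'\|_2+\|(W_\pm-V)''\|_2\le C\|w'\|_p. \]
Hence $E(V)\le E(W_\pm)+C\|w'\|_p^2$.

Extend $\Psi=\Psi_\pm$ to a bi-Lipschitz diffeomorphism of $\mathbb R$ with bounded derivatives up to order three. Then $(\Psi_*V)'\circ\Psi=V'+V\NL\Psi$, and the last term has $H^1$ norm at most $C\|V'\|_2$. Moreover
\[ \Big|\frac{\Psi'(x)\Psi'(y)}{(\Psi x-\Psi y)^2}-\frac1{(x-y)^2}\Big|\le\frac C{1+(x-y)^2}. \]
A change of variables therefore gives $E(\Psi_*V)\le E(V)+C\|V'\|_2^2$.

The supports of the two fields $\Psi_*V$ are a definite distance apart, so their cross term is at most $C\|w'\|_p^2$. Adding $Z$ costs at most $C(1+\|w'\|_p)$. Now apply Lemma \ref{diss}.
\end{proof}

\subsection{A bound for the iterates}

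\begin{lem}\label{Lp}
We have $\limsup_j\|w_j'\|_p\le C$. For large $j$, the field $w_j$ equals the true velocity at all marked points of $I$.
\end{lem}
\begin{proof}
We compare $w_j$ with the linear interpolation of the true velocities. The difference is created in $O_\pm$ with a factor $\beta_\pm<1$, and the dynamics does not increase it in the hyperbolic metric of a half-gap.

\emph{Step 1: the interpolation.}
Consider the intervals $H_i=F^i(H_0)$, $i\ge0$, where $H_0$ is either half of $M_k$. They are disjoint and do not contain $0$. The first ones are the half-gaps in $I$. The others have the form $g^j\mathsf F^r(H')$, $r\ge0$. Here $H'$ is a half of $M_N$, $\mathsf F$ is the pair of level $N$, and $g^j$ maps $J_{N-1}$ or $J_N$ onto a bridge of level $N$. We give such an interval the level $N+1+r$.

The map $F_{N-1}F_N$ has positive Schwarzian derivative on $(0,(1+c)x_{N-1})$. It sends this interval into $F_{N-1}J_N$, which has bounded hyperbolic diameter in it. So it contracts the hyperbolic metric by a definite factor. Thus $D\mathsf F^r\le C\theta^r$ on the two bridges in $I_N$.

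Consequently the closures of the $H_i$ cover $I$ except for one attracting cycle, and Lemma \ref{holder} holds at all levels. In the coordinate $x/d_N$, the endpoints of $\mathsf F^rH'$ have velocities $O(\eta_N)$, which converge to those of the cycle. Each application of $\mathsf F$ changes the slope by $O(\eta_N)$. The map $g^j$ changes the slope, taken relative to the ambient interval, by $O(\eta_N)$.

Let $\bar v$ be the continuous function on $I$ which is linear on each $H=H_i$ and equals the true velocity at its endpoints. Let $l=l(H)$ be the level of $H$ minus $k$. Let $m=m(x)$ be the largest level $\le N$ with $x\in I_m$. By (\ref{slopes}) and the previous paragraph, $|\bar v'|\le C(l+1)\Lambda^l$ on $H$. Integrating over $I_m$ with the help of Lemma \ref{holder}, and using linearity on the halves of $M_N$, we get
\begin{equation}\label{vbar}
|\bar v'|\le C\Lambda^{2l},\qquad|\bar v(x)/x|\le C\Lambda^{2(m-k)}\le C\Lambda^{2l}\qquad\text{on }H.
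\end{equation}
Put
\[ \Omega(x)=\max(|x|,d_N)^{-\alpha},\qquad\|w\|_*=\sup_{x\ne0}\frac{|w(x)|}{|x|\,\Omega(x)}. \]
We take $\Lambda^3\le\theta^{-\alpha}$, so that $\Lambda^{3(m-k)}\le C\Omega(x)$.

\emph{Step 2: propagation along the $H_i$.}
For $H=(a,b)$ let $D_H(x)=(x-a)(b-x)/(b-a)$. This lies between $\frac12\dist(x,\partial H)$ and $\dist(x,\partial H)$. By (\ref{schw}), $F$ contracts hyperbolic metrics, that is, $F'D_H\le D_{FH}\circ F$.

Let $\phi_j=w_j-\bar v$. By (\ref{transport}), on $H$ we have
\[ \phi_{j+1}\circ F=F'\phi_j+r\circ F,\qquad\phi_{j+1}'\circ F=\phi_j'+\phi_j\NL F+r'\circ F. \]
Here $r$ vanishes at the endpoints of $FH$, and $r'\circ F=\bar v\NL F+\dot F'/F'+\text{const}$.

Let $L(H)=\min(1,|H|/\dist(H,0))$. By (\ref{vbar}), the oscillation of $r'$ on $FH$ is at most $CL(H)\Lambda^{2l}$. The same bound therefore holds for $|r'|$ and for $|r|/D_{FH}$. Also $D_H|\NL F|\le CL(H)$.

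The intervals $H_0,\dots,H_i$ are disjoint, and their levels do not exceed that of $H_i$. Except for a half of $M_N$, they stay at distance at least $c^{l+1}$ from $0$, where $l=l(H_i)$. Comparison with $\int dx/|x|$ gives $\sum_{i'\le i}L(H_{i'})\le C(l+1)$.

It remains to start the induction on $H_0$. For $j\ge2$, the terms of $w_j$ which come from $Z$ form a field with bounded derivative on $H_0$, equal to $\bar v$ at the endpoints. The only other term is $(F\Psi_\pm)_*(\zeta W_\pm)$, where $W_\pm$ is built from $w_{j-2}$. At the point $F\Psi_\pm(-y^{\beta_\pm})$ it is at most
\[ (1+C\delta)\beta_\pm\,(\mathsf k_{\beta_\pm}*|u_\pm|)(\log y)\,D_{H_0}\le\tfrac45\|w_{j-2}\|_*\Omega(y)D_{H_0}. \]
Here we used $\beta_\pm<3/4$, the inequality $\Omega(ye^t)\le e^{\alpha|t|}\Omega(y)$, and the smallness of $\delta$ and $\alpha$. The derivative of this term is at most $C\|w_{j-2}\|_*\Omega(y)$.

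Hence, for $x\in H=H_i$ and $j\ge i+2$,
\begin{align}
|\phi_j(x)|&\le D_H(x)\big(C\Lambda^{3l}+\tfrac45\|w_{j-i-2}\|_*\Omega(y)\big),\label{b0}\\
|\phi_j'(x)|&\le C(l+1)\big(\Lambda^{3l}+\|w_{j-i-2}\|_*\Omega(y)\big).\label{b1}
\end{align}
Here $y$ is defined by $x=F^{i+1}\Psi_\pm(-y^{\beta_\pm})$. The terms with $y$ are absent if $x\notin F^{i+1}(O_\pm)$. In particular $\phi_j$ vanishes on $\partial H$. It also vanishes on $\partial I$, by the definition of $T$. This proves the second assertion of the lemma.

\emph{Step 3: comparison of $y$ and $x$.}
Let $n\le N$ be the largest index such that $J_n$ lies on the side $\pm$ and $y\le d_n$. Then $\max(y,d_N)\asymp d_n$ and $\max(|x|,d_N)\asymp d_m$. We claim that
\[ D_H(x)\le C\theta^{n-m}d_m. \]
This is clear if $n\le m+2$, because $D_H(x)\le|x|$. If the level of $H$ is at least $n-2$, it follows from Lemma \ref{holder}. Otherwise $H$ is a half of some $G_j$ with $j\le q_{n-1}$. Then $B=g^jJ_n$ is a bridge of level $n$ in $I_m$, adjacent to $H$, and $x\in\Psi_B([-1,0])$. So $D_H(x)\le C|B|$, and the claim follows again.

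Since $d_{n+1}\ge cd_n$, we conclude for small $\alpha$ that
\begin{equation}\label{yx}
\frac{D_H(x)}{|x|}\,\frac{\Omega(y)}{\Omega(x)}\le\sup_{r\ge0}\min(1,C\theta^r)\,C^{\alpha(r+1)}\le\frac98,\qquad\Omega(y)\le CD_H(x)^{-C\alpha}.
\end{equation}
Lemma \ref{holder} also gives $D_H(x)\Lambda^{3l}\le C|x|\Lambda^{3(m-k)}\le C|x|\Omega(x)$.

\emph{Step 4: conclusion.}
On the intervals $H_i$ with $i\le j/2$ we use (\ref{vbar}), (\ref{b0}) and (\ref{yx}). On $O_\pm$, the definition of $T$ gives $|w_j|\le|Z|+C\sqrt\delta\,\|w_{j-1}\|_*$.

The rest of $I$ consists, up to endpoints, of at most $q$ intervals around the attracting cycle. Call their union $R_j$. For fixed $N$, its length decays exponentially in $j$, and $w_j=\bar v$ on $\partial R_j$. Differentiating the definition of $T$ gives
\[ \|w_{j+1}'\|_\infty\le\|w_j'\|_\infty+C_N(1+\|w_j\|_*). \]
Altogether, as $j\to\infty$,
\[ \|w_j\|_*\le C+\tfrac9{10}\max_{j/3\le j'<j}\|w_{j'}\|_*+o(1)\max_{j'<j}\|w_{j'}\|_*. \]
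So $\|w_j\|_*$ is bounded, and then $\limsup\|w_j\|_*\le10C$.

It follows that $\|w_j'\|_\infty\le C_Nj$, so $\int_{R_j}|w_j'|^p\to0$. On $O_\pm$ we have $|w_j'|\le C\dist(x,I)^{-C\alpha}$ for large $j$. On the intervals $H=H_i$ with $i\le j/2$, the estimates (\ref{b1}) and (\ref{yx}) give
\[ \int_H|w_j'|^p\le C\Lambda^{4pl}|H|^{1-Cp\alpha}. \]
By Lemma \ref{holder}, the sum of these integrals is bounded once $Cp\alpha\le\kappa$ and $\Lambda^{4p}\theta<1$.
\end{proof}

\subsection{Proof of Proposition \ref{main}}

By Lemmas \ref{flux} and \ref{Lp}, $c\,\mathcal D(w_j)\le C+E(w_j)-E(w_{j+1})$ for large $j$. Since $E\ge0$, there are arbitrarily large $j$ with $\mathcal D(w_j)\le C$. Fix one, and let $u_\pm$ belong to $w_j$.

Let $\mathcal D_m$ be the part of $\mathcal D(w_j)$ which comes from the window $[\log(cd_m),\log(Cd_m)]$. The windows have bounded overlap, so $\sum\mathcal D_m\le C$. On the $m$-th window, $u_\pm$ has $C^{1/2}$ norm at most $C^{m-k+1}$, because $\|w_j'\|_2\le C$.

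We now argue as in the Brezis--Gallouet inequality \cite{BG}. Average $u_\pm$ over dyadic subintervals of the window shrinking to a given point. The squares of the differences of consecutive averages sum to at most $C\mathcal D_m$. After $C(m-k+1)$ steps the average is within $2^{k-m}$ of the value at the point. The averages of $u_+$ and $u_-$ over the whole window differ by at most $C\sqrt{\mathcal D_m}$. Since $w_j$ is the true velocity at the marked points, including $x_m$, Cauchy--Schwarz gives
\[ b_m\le C\sqrt{(m-k+1)\mathcal D_m}+C2^{k-m}. \]
Squaring and summing proves the proposition. \qed

\begin{prop}\label{decay}
There is $\lambda<1$ such that $\varepsilon_n+\eta_n\le C\lambda^n$ for $n\le N$, uniformly in $s$ and $N$.
\end{prop}
\begin{proof}
By (\ref{rec}) and Proposition \ref{main}, for large $k$,
\[ \sum_{n=k}^N\frac{e_n^2}{n-k+1}\le C\mathsf M_k^2. \]
If the maximum defining $\mathsf M_k$ is attained at $n$, this gives $\Lambda^{2(n-k)}\le C(n-k+1)$. So $n-k$ is bounded, and $\mathsf M_k\le Ce_k$ by (\ref{rec}).

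The harmonic series diverges. Hence there is a fixed $R'$ such that, whenever $k+R'\le N$, some $n\in(k,k+R']$ has $e_n\le e_k/2$. Together with $e_{n+1}\le Ce_n$, this gives $e_n\le C\lambda^n$.
\end{proof}

\section{Universality}

\subsection{Proof of Theorem 1 and of the Corollary}

Integrate Proposition \ref{decay} over $s\in[0,1]$ and let $N\to\infty$. For corresponding intervals of $f$ and $\tilde f$ put $r(A)=\log(|\tilde A|/|A|)$. Let $B$ be a bridge of level $n$, and $A\subset B$ a bridge or gap of level $n+1$. We obtain
\begin{equation}\label{close}
|r(A)-r(B)|\le C\lambda^n,\qquad\|\tilde\Phi_{\tilde B}-\Phi_B\|_{C^2[0,1]}\le C\lambda^n.
\end{equation}
So $e^{r(B)}$ converges, as $B$ shrinks to a point of $K$, to a positive continuous function $\varphi$ on $K$.

Extend $\varphi$ positively and continuously to each gap $G$, so that $\int_G\varphi=|\tilde G|$. By (\ref{close}), this can be done so that $\log\varphi$ oscillates by at most $C\lambda^n$ on each bridge of level $n$. Both $K$ and $\tilde K$ have measure zero. Hence $h(x)=\int_0^x\varphi$ is a $C^1$-diffeomorphism which maps each $G_j$ onto $\tilde G_j$. It conjugates the two maps at the endpoints of the gaps, and so on $K$.

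The bridge of level $n$ containing $0$ contains $I_{n+1}$, and $d_n\ge c^n$. This gives the estimate at $0$, and proves Theorem 1.

A $C^1$-diffeomorphism preserves Hausdorff dimension. Lemma \ref{holder} gives $\dim_HK\le1-\kappa$. Each bridge $g^iJ_{n-1}$ contains the bridges $g^iJ_{n+1}$ and $g^iF_{n-1}J_n$, and between them the gap $g^iM_n$. All three have lengths comparable to its own. This produces a Cantor subset of $K$ of dimension at least $c$.

Finally, fix one map $f_*$ with the given exponent. The maps $f_*(\cdot-\tau)$ realize every irrational rotation number, and share the constants of Section 2. This proves the Corollary. \qed

\subsection{Proof of Theorem 2}

We have $f^{q_n}(U)=g(o_{q_n})\in K$ and $o_{q_n}\in J_{n-1}\setminus J_{n+1}$. So $\sigma(n)\asymp1$ by Proposition \ref{bounds}. Both intervals in the definition of $\sigma(n)$ lie in the bridge $gJ_{n-3}$, on which $\log h'$ oscillates by $O(\lambda^n)$. This proves the first claim.

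For the second, glue an arc to the two ends of $I_k$. Extend the pair of level $k$ smoothly, so that it maps this arc diffeomorphically onto $M_k$. The result is the inverse of a map in our class, which we call the \emph{induced map}.

Suppose $\rho$ is the golden mean and the exponent is symmetric. After a reflection if necessary, the induced map has the same rotation number and exponent. Its scalings are $\sigma(n+k-1)+O(\theta^n)$. Comparing the induced maps of levels $k$ and $k+1$ gives $\sigma(n+1)-\sigma(n)=O(\lambda^n)$. The limit is independent of $f$ by the first claim. \qed

\subsection{Proof of Theorem 3}

Translate coordinates so that the critical value is $0$ for all $t$. Unless $t$ is indicated, objects refer to $t=0$. Let $B_i=g^iJ_{n-1}$ and $P_n=\sum_{i=1}^{q_n}|B_i|^{-1}\ge q_n$. For bounded type, all pieces into which a bridge splits are comparable to it. So $P_n\le P_{n+1}\le CP_n$.

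The function $\chi=(\partial_tg)\circ f$ extends continuously to $S^1\setminus U$. For $x\in J_{n-1}$ and $X=|x/x_{n-1}|^{\beta_n}$,
\begin{equation}\label{dt}
\partial_tF_n(x)=\sum_{i=1}^{q_n}\frac{|B_{q_n}|\,\Phi_{B_{q_n}}'(X)}{|B_i|\,\Phi_{B_i}'(X)}\,\chi(g^ix)=d_nS_n(x)\,\mathsf m_{n,x}(\chi).
\end{equation}
Here $S_n\asymp P_n$, and $\mathsf m_{n,x}$ is a probability measure.

\emph{Step 1: for continuous $\chi$, $\mathsf m_{n,x}(\chi)$ converges uniformly in $x$ to a number $\mathsf m(\chi)$.}
Let $\Gamma_n$ be the convex hull of these values for both branches of the pair of level $n$. By the chain rule, the measures of a later level are convex combinations of those of level $n$. So the $\Gamma_n$ are nested.

For even $r$, each measure of level $n+r+1$ gives weight at least $c(r)>0$ to some $\mathsf m_{n,x}$ with $x\in J_{n+r-1}$. By (\ref{dt}), the values for such $x$ differ by at most $C\theta^r+o(1)$. Thus
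\[ |\Gamma_{n+r+1}|\le(1-c(r))|\Gamma_n|+c(r)(C\theta^r+o(1)). \]
So $\lim|\Gamma_n|\le C\theta^r$ for every even $r$.

\emph{Step 2: $\mathsf m(\chi)\ne0$.}
Let $v_0$ be the velocity of the critical value in the original coordinate, and let $Y=(\partial_tf)\circ g\ge c$ be computed in that coordinate. Then $\chi\circ g=g'(v_0-Y)-v_0$. In (\ref{dt}), the terms with $v_0$ and $i\ge2$ telescope. This leaves $-\partial_tF_n\ge cd_nP_n-C$.

For $n_0\le m<n$, the bridge $f^{q_m}(B_{q_n})=F_m^{-1}(B_{q_n})$ is one of the $B_i$, and has length at most $Cd_n$. So $d_nP_n\to\infty$, and the claim follows. The rest of the proof uses only this consequence of monotonicity.

\emph{Step 3: comparison of two families.}
Let $\epsilon$ be small, $|t|P_n\le\epsilon$, and $0\le x/x_{n-1}\le1+C\epsilon$. Then $|g_t^ix-g^ix|\le C\epsilon|B_i|$ for $i\le q_n$. Indeed, as long as this holds, (\ref{sum}) shows that derivatives along the orbit change by a factor $1+O(\epsilon)$. This gives $|\partial_tg_t^ix|\le C|B_i|P_n$, which continues the induction. Hence, in the coordinate $x/d_n$, both branches of the pair of level $n$ satisfy
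\[ F_t=F_0+t\,\partial_tF+O(\epsilon^2)+o(1),\qquad|\partial_tF_t|\asymp P_n, \]
and $\partial_tF_t$ has constant sign.

By (\ref{close}), the rescaled pairs of $f_0$ and $\tilde f_0$ differ by $o(1)+O(\epsilon^2)$ on the $C\epsilon$-neighborhood of $I_n$. By (\ref{close}), (\ref{dt}) and Step 1, the ratio $\partial_tF/\partial_t\tilde F$ equals $L+o(1)+O(\epsilon)$ there, where
\[ L=\mathsf m(\chi)\big/\mathsf m\big((\tilde\chi\circ h)/h'\big). \]
By Step 2, $L$ is finite and nonzero.

Given small $t$, choose $n$ with $c\epsilon\le|t|P_n\le\epsilon$. Then the pair of $f_t$ lies between the pairs of $\tilde f_{Lt(1-C\epsilon)}$ and $\tilde f_{Lt(1+C\epsilon)}$. Ordered pairs have lexicographically ordered itineraries, and hence ordered rotation numbers. As $\epsilon$ is arbitrary, the ratio of each endpoint of $\tilde{\mathcal L}_n$ to the corresponding endpoint of $\mathcal L_n$ tends to $L$.

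\emph{Step 4: $\dist(0,\mathcal L_n)\le C|\mathcal L_n|$.}
Fix $\epsilon$, and let $m=n-r$ with $r$ large and fixed. The gap $G_{q_n}$ is the image of $M_m$ under boundedly many iterates of the pair of level $m$. Move $t$ in the direction which brings this gap towards $0$. All intermediate gaps move the same way, so none of them reaches $0$ before it has passed. Its endpoints move with speed at least $cd_mP_m$. For large $r$, it therefore sweeps completely across $0$ while $|t|\le\epsilon/P_m$. During the sweep, $t\in\mathcal L_n$.

Meanwhile the point $f_t^{q_n-q_m-q_{m-1}}(0)$ crosses $M_m$. This point and the endpoints of $M_m$ move with speed at most $Cd_mP_m$, because the inverse branches of the pair have bounded derivatives. So the sweep lasts at least $c/P_m$.

Steps 3 and 4 give $|\tilde{\mathcal L}_n|/|\mathcal L_n|\to|L|$.

For the golden mean and a symmetric exponent, apply this to the induced families of levels $k$ and $k+1$. They have the same deep return maps as $f_t$, and their sums $P_n$ are comparable to those of $f_t$. So they satisfy the conclusion of Step 2. Their locking intervals are $\mathcal L_{n+k-1}$ and $\mathcal L_{n+k}$. Thus $|\mathcal L_{n+1}|/|\mathcal L_n|$ converges, and by the first claim the limit does not depend on the family. \qed

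\appendix
\section{Proof of Lemma \ref{diss}}

The energy $E(w)$ is $2\pi$ times the Dirichlet integral of the harmonic extension of $w'$ to the upper half-plane. The logarithm maps the half-plane onto a strip of height $\pi$, with boundary values $u_\pm+u_\pm'$. Put $\hat u_\pm=\widehat{u_\pm'}/(i\xi)$. Solving the Dirichlet problem in the strip gives
\[ E(w)=\int\xi(1+\xi^2)\Big[\coth\pi\xi\,\big(|\hat u_+|^2+|\hat u_-|^2\big)-\frac{2\operatorname{Re}\big(\hat u_+\overline{\hat u_-}\big)}{\sinh\pi\xi}\Big]d\xi. \]
Apply the same formula to $W_\pm$, using $\hat{\mathsf k}_\beta(\xi)=1/\cosh(\pi\xi/\beta)$. After rescaling $\xi$, we find
\[ E(W_\pm)=\int\xi(1+\xi^2)\,m_{\beta_\pm}(\xi)\,|\hat u_\pm|^2d\xi,\qquad m_\beta(\xi)=\frac{\beta^2+\xi^2}{1+\xi^2}\tanh\frac{\pi\xi}\beta. \]

\begin{lem}\label{tanh}
For $\xi>0$, $m_\beta(\xi)$ increases strictly with $\beta$. If $1/4\le\beta\le1$, then $m_\beta(\xi)\le\tanh\pi\beta\xi$.
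\end{lem}
\begin{proof}
Let $\phi(r)=2\pi r/\sinh2\pi r$. This function decreases, and $1/\phi(r)\ge1+6.5r^2+12.9r^4$. The derivative of $\log m_\beta$ with respect to $\log\beta$ is $2/(1+r^2)-\phi(r)>0$, where $r=\xi/\beta$. This proves the first claim. It also gives, with $r=\xi x$,
\[ \log\frac{\tanh\pi\beta\xi}{m_\beta(\xi)}=\int_1^{1/\beta}\Big[\frac2{1+r^2}-\phi(r)-\phi(r/x^2)\Big]\frac{dx}x. \]
With $z=r^2$, the first two terms together are at least $(1+11z)/(1+7z+6z^2)$.

If $\xi\le0.8\beta$, then $z\le2/3$ and this fraction is at least $1$. So the integrand is nonnegative.

If $\beta\ge1/2$, then $\phi(r/x^2)\le\phi(r/4)\le1/(1+0.4z+0.05z^2)$. The integrand is again nonnegative, because
\[ (1+11z)(1+0.4z+0.05z^2)-(1+7z+6z^2)=z(4.4-1.55z+0.55z^2)\ge0. \]

There remains the case $1/4\le\beta\le1/2$ and $\xi\ge0.8\beta$. With $y=2\pi\beta\xi$,
\[ \frac{1+m_\beta}{1-m_\beta}\le1+\frac{2(\beta^2+\xi^2)}{1-\beta^2}\le1+0.54y+0.87y^2\le1+y+\frac{y^2}2+\frac{y^3}6\le e^y. \]
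This is the required inequality.
\end{proof}

For an admissible exponent we can choose $\beta_\pm'>\beta_\pm$ in $[1/4,3/4]$ with $\beta_+'+\beta_-'=1$. By Lemma \ref{tanh}, for $\xi>0$,
\[ \prod_\pm\big(\coth\pi\xi-m_{\beta_\pm}\big)>\prod_\pm\big(\coth\pi\xi-\tanh\pi\beta_\pm'\xi\big)=\frac1{\sinh^2\pi\xi}. \]
So the integrand of $E(w)-E(W_+)-E(W_-)$ is a positive definite form in $(\hat u_+,\hat u_-)$ for each $\xi\ne0$.

As $|\xi|\to\infty$, this form is asymptotic to $|\xi|\sum_\pm(1-\beta_\pm^2)|\hat u_\pm|^2$. As $\xi\to0$, it equals
\[ \Big(\frac1\pi+o(1)\Big)|\hat u_+-\hat u_-|^2+\pi\xi^2\sum_\pm\Big(\frac12-\beta_\pm+o(1)\Big)|\hat u_\pm|^2. \]
Since $\beta_++\beta_-<1$, the form is everywhere at least a constant times
\[ |\hat u_+-\hat u_-|^2+\frac{\xi^2}{1+|\xi|}\big(|\hat u_+|^2+|\hat u_-|^2\big). \]
By Plancherel's theorem, the integral of this expression is comparable to $\mathcal D(w)$. \qed

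\medskip
For fixed $\xi$, the form becomes indefinite as $(\beta_-,\beta_+)\to(1,0)$. So this argument cannot reach the whole region $\beta_-+\beta_+<1$.

\end{document}
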